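# An invariant Fatou component in ℂ² with a continuum of constant limit maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jupiter and Lilov gave necessary conditions for an invariant nonrecurrent Fatou component of an automorphism of ℂ², all of whose limit maps are constant, to have more than one limit map. They left open whether this can happen. We show that it can: the constant limits can fill a closed annulus in a line of fixed points. Hence limit sets of invariant Fatou components need not be unique, even when the orbits are bounded. We also sharpen their necessary condition on the multiplier.

## 1. Introduction

Let $F$ be a holomorphic automorphism of $\mathbb C^2$. As in [JL], its Fatou set is the largest open set on which the iterates $F^n$, $n\ge0$, form a normal family with limits in $\mathbb C^2$. A component $\Omega$ is *invariant* if $F(\Omega)=\Omega$. It is *nonrecurrent* if no orbit in $\Omega$ accumulates in $\Omega$. A *limit map* is a locally uniform limit of $F^{n_j}|_\Omega$ with $n_j\to\infty$. When all limit maps are constant, $\Sigma$ denotes the set of their values. It is then the $\omega$-limit set of every point of $\Omega$.

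### Previous results

**Theorem (Jupiter–Lilov [JL, Theorem 1.1]).** *Let $\Omega$ be an invariant nonrecurrent Fatou component whose limit maps are all constant, and suppose that $\Sigma$ has more than one point. Then $\Sigma$ is uncountable, has no isolated points, and lies in a curve of fixed points. Along $\Sigma$ the eigenvalues of $DF$ are $1$ and a constant $\alpha=e^{2\pi i\theta}$, where $\theta\in\mathbb R$ is not Diophantine.*

Jupiter and Lilov did not know whether such a component exists. They observed that it does not for polynomial automorphisms. For moderately dissipative Hénon maps, Lyubich and Peters [LP] proved that the orbits in any invariant nonrecurrent component converge to a single fixed point.

For general automorphisms, Boc Thaler, Bracci and Peters [BBP, §1] list as open the question whether all limit maps on an invariant nonrecurrent component have the same image. Reppekus [Re, §1] records that no example with more than one rank 0 limit map is known. The more recent examples of Fatou components with several limit sets, in [BBS] (at infinity) and in [B], have nonconstant limit maps.

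### New results

Write $(x,y)$ for the coordinates of $\mathbb C^2$, and let $L=\{y=0\}$.

**Theorem A.** *There is an automorphism $F$ of $\mathbb C^2$ with an invariant nonrecurrent Fatou component on which all limit maps are constant and*
$$\Sigma=K\times\{0\},$$
*where $K\subset\mathbb C$ is a compact annulus bounded by two disjoint Jordan curves. The map $F$ fixes $L$ pointwise, and $DF=\mathrm{Id}$ along $L$.*

*Moreover, there is an integer $N$ such that the same holds for every automorphism $\widetilde F$ for which $\widetilde F-F$ is divisible by $y^N$.*

This answers the question of [JL] affirmatively and the uniqueness question negatively. In the example $\alpha=1$. No other root of unity can occur.

**Theorem B.** *In the Jupiter–Lilov theorem, either $\alpha=1$, or $\theta$ is irrational and not a Brjuno number.*

The Brjuno case follows quickly from a known linearization theorem. We do not decide whether irrational non-Brjuno values occur.

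### The idea

We build a polynomial vector field which, in suitable coordinates $(z,A)$, reads
$$\dot z=(A+Q(z))^{-3},\qquad \dot A=0.$$
Here $z$ lies on a flat cylinder with a fold in each boundary circle. A turn around the cylinder adds $1$ to $A$. A passage through a fold divides $A$ by $4$, up to a translation.

We find a trajectory that crosses the cylinder back and forth, making about $7\cdot2^k$ turns during its $k$-th crossing. Thus $A$ essentially doubles from one crossing to the next, which forces $y\to0$. Meanwhile the differences between the values of $A$ on nearby trajectories are divided by $4$, which makes the limit maps constant.

The link between such trajectories and affine structures goes back to Abate and Tovena [AT]. Geometrically growing transit times with a controlled phase appear, in a different setting, in work of Astorg and Boc Thaler [ABT].

Throughout, $c$ and $C$ denote positive constants that may change from line to line.

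## 2. Reduction to a vector field

Sections 3 and 4 prove the following statement.

**Proposition 2.1.** *There exist a polynomial vector field $X=y^3u(x)\partial_x+y^4u_1(x,y)\partial_y$, an annulus $K$ as in Theorem A, constants $t_*,\eta,M>0$, and a bounded holomorphic map*
$$\Phi:\{(\tau,w):\operatorname{Re}\tau>t_*,\ |\operatorname{Im}\tau|<2,\ |w|<2\}\to\mathbb C^2$$
*such that, with $t=\operatorname{Re}\tau$:*

- (a) $\partial_\tau\Phi=X\circ\Phi$;
- (b) $|y\circ\Phi|\le t^{-\eta}$ *and* $|\det D\Phi|\ge t^{-M}$;
- (c) $\Phi(\tau,w)-\Phi(t,0)\to0$ *uniformly as* $t\to\infty$;
- (d) *the accumulation set of $\Phi(t,0)$ as $t\to\infty$ is $K\times\{0\}$.*

Since $X$ vanishes on $L$, its time-one map $\varphi$ is holomorphic near $L$. The next lemma is an analogue, along a line, of the jet interpolation at a point in [W, BF]. See also [V] for vector fields vanishing on a line.

**Lemma 2.2.** *For every $N\ge3$ there is an automorphism $F$ of $\mathbb C^2$ such that $F-\varphi$ is divisible by $y^N$.*

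*Proof.* For $j\ge1$ let $\mathcal G_j$ be the group of formal maps
$$\Big(x+\sum_{i\ge j}a_i(x)y^i,\ \ y+\sum_{i\ge j}b_i(x)y^{i+1}\Big),\qquad a_i,b_i\in\mathbb C[x].$$
The leading term $(a_j,b_j)$ defines a homomorphism $\mathcal G_j\to(\mathbb C[x]^2,+)$ with kernel $\mathcal G_{j+1}$. The derivation $X$ raises the order in $y$ by at least $3$. Its Lie series therefore shows that the expansion of $\varphi$ in $y$ belongs to $\mathcal G_3$.

For $n\ge0$ and $s,x_0\in\mathbb C$, consider the map
$$(x,y)\mapsto\big(x_0+(x-x_0)e^{j\mu},\ ye^{-n\mu}\big),\qquad \mu=s(x-x_0)^ny^j .$$
It preserves $\mu$, so it is an automorphism, with inverse given by $s\mapsto-s$. It belongs to $\mathcal G_j$ and has leading term $s\,(j(x-x_0)^{n+1},-n(x-x_0)^n)$. Compositions of these maps therefore realize the leading terms
$$\big(j(x-x_0)h,\ -(x-x_0)h'\big),\qquad h\in\mathbb C[x].$$
Subtracting the case $x_0=1$ from the case $x_0=0$ gives $(jh,-h')$. Replacing $h$ by $xh$ gives $(jxh,-h-xh')$. Subtracting this from $(jxh,-xh')$ gives $(0,h)$. So every leading term is realized by an automorphism in $\mathcal G_j$.

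Start with $F_3=\mathrm{id}$. If $F_j^{-1}\circ\varphi\in\mathcal G_j$, compose $F_j$ on the right with an automorphism having the same leading term as $F_j^{-1}\circ\varphi$. The result $F_{j+1}$ satisfies $F_{j+1}^{-1}\circ\varphi\in\mathcal G_{j+1}$. Take $F=F_N$. ∎

**Proof of Theorem A.** Fix $N\ge3$ with $\eta N>2M+2$. Let $F$ be any automorphism with $F-\varphi$ divisible by $y^N$. It fixes $L$ pointwise, and $DF=\mathrm{Id}$ along $L$. For large $t_{**}$ consider the domain
$$D=\{(\tau,w):\ t>t_{**},\ \max(|\operatorname{Im}\tau|,|w|)<1-2/t\}.$$
Let $\xi\in D$ and $\xi^+=\xi+(1,0)$. By (a), (b) and the boundedness of $\Phi$,
$$F(\Phi(\xi))=\Phi(\xi^+)+O(t^{-\eta N}).$$

By Cauchy's estimates, the first and second derivatives of $\Phi$ are uniformly bounded near $\xi^+$. By (b), $\|D\Phi(\xi^+)^{-1}\|\le Ct^M$. On the ball of radius $t^{-M-2}$ about $\xi^+$ we thus have $D\Phi(\xi^+)^{-1}D\Phi=\mathrm{Id}+O(t^{-2})$. The image of this ball contains the ball of radius $ct^{-2M-2}$ about $\Phi(\xi^+)$. Hence
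$$F(\Phi(\xi))=\Phi(\xi')\quad\text{for some $\xi'$ with }|\xi'-\xi^+|\le t^{-2}.\tag{2.1}$$
In passing from $\xi$ to $\xi'$, the quantity $1-2/t$ increases by $(2+o(1))t^{-2}$. So $\xi'\in D$.

Thus $\Phi(D)$ is a bounded connected open set that $F$ maps into itself. By Montel's theorem it lies in a Fatou component $\Omega$. Since $F$ permutes the Fatou components, $F(\Omega)=\Omega$.

Iterating (2.1) gives $F^n(\Phi(\xi))=\Phi(\xi_n)$ with $\xi_n-(n,0)$ bounded. By (a) and (b), $\partial_\tau\Phi\to0$ as $t\to\infty$. Together with (c), this gives
$$F^n(\Phi(\xi))-\Phi(n,0)\to0 .$$
Every limit map is therefore constant on $\Phi(D)$, and hence on $\Omega$. By (d) and $\partial_\tau\Phi\to0$, the set of limit values is $K\times\{0\}$.

Finally, a fixed point in $\Omega$ would be the value of every limit map. Since $\Sigma$ has more than one point and consists of fixed points, $\Sigma\cap\Omega=\emptyset$. So $\Omega$ is nonrecurrent. ∎

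## 3. Construction of the vector field

Fix the constants
$$H=511,\qquad a=513,\qquad \ell=10^{-5},\qquad q=-\tfrac35\,ia,\qquad \nu=\frac{\log4}{2\pi}<\frac14 .$$
Note that $a-H=2$ and $a+H=1024=8^3(a-H)$.

### 3.1. A sphere with an affine structure

Start with the cylinder $\mathcal C=\{|\operatorname{Im}z|\le H\}/\mathbb Z$. Divide its upper boundary into the arcs
$$I=iH+[-\ell,0],\qquad I'=iH+[0,64\ell],\qquad J=iH+[64\ell,1-\ell].$$
Put
$$Tz=-iH+64(z-iH).$$
Glue $z\in I$ to $-Tz\in I'$. This identifies the endpoints of $J$. To the resulting loop attach the half-infinite cylinder obtained from $J+i[0,\infty)$ by identifying its vertical sides by translation. Add a point at its end. Do the same on the lower boundary, symmetrically under $z\mapsto-z$.

The result is a topological sphere $S$. Let $p_\pm$ be the images of $\pm iH$, and let $r_\pm$ be the images of $\pm(iH-\ell)$. Away from these four points and the two ends, the coordinates $z$ form an atlas with complex affine transition maps.

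A punctured neighbourhood of $v\in\{p_\pm,r_\pm\}$ is a sector of angle $\vartheta$ in an affine coordinate $\xi$, whose initial side is glued to its final side by $\xi\mapsto\mu e^{i\vartheta}\xi$. At $p_\pm$ there is one half-disc and $(\mu,\vartheta)=(64,\pi)$. At $r_\pm$ there are three half-discs and $(\mu,\vartheta)=(1/64,3\pi)$.

Define $\beta_v$ by $2\pi i\beta_v=\log\mu+i\vartheta$. Then $\xi^{1/\beta_v}$ is a holomorphic coordinate that fills in the puncture $v$. The ends are filled in by exponential coordinates. We record $\beta_v$ and define a second exponent $e_v$:
$$\beta_{p_\pm}=\tfrac12-3i\nu,\quad e_{p_\pm}=\tfrac12-i\nu,\qquad\qquad \beta_{r_\pm}=\tfrac32+3i\nu,\quad e_{r_\pm}=\tfrac12+i\nu .$$

By uniformization we identify $S$ with the Riemann sphere, with coordinate $x$. We normalize so that the ends are $0$ and $\infty$, and the involution $z\mapsto-z$ is $x\mapsto1/x$. Let $K\subset\mathbb C^*$ be the image of $\mathcal C$. It is the compact annulus bounded by the images of $J$ and $-J$.

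The function $(d^2z/dx^2)/(dz/dx)$ does not depend on the affine chart. It has simple poles with residue $\beta_v-1$ at each $v$ and residue $-1$ at $0$, and it vanishes at $\infty$. Hence
$$\frac{dz}{dx}=\mathrm{const}\cdot x^{-1}\prod_v(x-v)^{\beta_v-1}.\tag{3.1}$$

### 3.2. A slit strip

Call the points of $V=V_+\cup V_-$ *vertices*, where
$$V_+=iH+\{-\ell,0,64\ell\}+\mathbb Z,\qquad V_-=-V_+ .$$
Let $U$ be the strip $\{|\operatorname{Im}z|<H+1\}$ minus the closed vertical rays going up from $V_+$ and down from $V_-$. It is simply connected.

The projection of $\{|\operatorname{Im}z|<H\}$ to $S$ continues through the gluings to a $1$-periodic, locally injective holomorphic function
$$x:U\to\mathbb C^*\setminus\{p_\pm,r_\pm\}.$$
Above $I$ and $I'$ the continuation is determined by $x(z)=x(-Tz)$. Above $J$ it takes values in the attached cylinder. Both $x$ and $1/x$ are bounded, and $x(-z)=1/x(z)$.

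Choose a branch on $U$ of
$$E_0(z)=\prod_v(x(z)-v)^{e_v}.$$
It is $1$-periodic, because the core circle of $\mathcal C$ separates $p_-,r_-$ from $p_+,r_+$, and $e_{p_-}+e_{r_-}=1$.

Since $p_+p_-=r_+r_-=1$ and $\sum e_v=2$, the function $E_0(-z)$ is a constant multiple of $x(z)^{-2}E_0(z)$. The constant is $1$, as one sees at $z=0$, where $x^2=1$. Also $x'(-z)=x(z)^{-2}x'(z)$. Therefore $x'/E_0$ is even.

Let $U_0=\{-\ell<\operatorname{Re}z<0,\ |\operatorname{Im}z-H|<1/64\}$. Both $U_0$ and $T(U_0)$ lie in $U$. A small half-circle in $\mathcal C$ from $\pm I$ to $\pm I'$ projects, after joining its ends along the seam, to a positive loop around $p_\pm$. The monodromy of $E_0$ along this loop is $\exp(2\pi ie_{p_\pm})=-4$. Thus
$$x(-\varepsilon Tz)=x(\varepsilon z),\qquad E_0(-\varepsilon Tz)=-4E_0(\varepsilon z)\qquad(z\in U_0,\ \varepsilon=\pm1).\tag{3.2}$$

Put $\delta(z)=\min(1,\operatorname{dist}(z,V))$. We claim that for some $\kappa\in(0,1)$ we have, on $U$,
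$$|x'|+|x'/E_0|\le C\delta^{\kappa-1},\qquad |x'|\ge c\,\delta^{C},\qquad c\,\delta^{1-\kappa}\le|E_0|\le C.\tag{3.3}$$
Away from the vertices this follows from periodicity and compactness. Indeed, $x$ continues across $\partial U\setminus V$ from either side, remaining locally injective and avoiding the six special points.

Near a vertex $z_0$ lying over $v$, the argument of $z-z_0$ is bounded in $U$. Hence
$$|x'|\asymp\delta^{\operatorname{Re}(1/\beta_v)-1},\qquad |E_0|\asymp\delta^{\operatorname{Re}(e_v/\beta_v)}.$$
It therefore suffices to check that $0<\operatorname{Re}(e_v/\beta_v)<1$ and $\operatorname{Re}((1-e_v)\overline{\beta_v})>0$. At $p_\pm$ these two numbers are $(\frac14+3\nu^2)/(\frac14+9\nu^2)$ and $\frac14-3\nu^2$. At $r_\pm$ they are $\frac13$ and $\frac34-3\nu^2$. Since $0<\nu<\frac14$, this proves (3.3).

A holomorphic function on $U$ with derivative $O(\delta^{\kappa-1})$ extends continuously to $V$ and is bounded on bounded sets. We use this without further comment.

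### 3.3. The function Q

**Lemma 3.1.** *There is a Laurent polynomial $f$ such that the function*
$$Q(z)=\int_0^z f(x)\,\frac{x'}{E_0}\,dz$$
*has the following properties.*

1. *$Q$ is odd and $Q(z+1)=Q(z)+1$.*
2. *$Q(iH)=q$ and $\int_I(Q-q)\,dz=0$.*
3. *Let $P(z)=Q(z)-z$, and let $G$ be the primitive of $3P$ with $\int_0^1G=\frac32\int_0^1P^2$. Then $g:=\operatorname{Im}G(iH)$ satisfies $-\frac1{60}<g<0$.*

*Proof.* Consider the tree $Y=[-1,1]\cup[-iH,iH]\cup I\cup(-I)$. Its image $\Gamma=x(Y)$ is a Jordan curve with one arc attached on each side. It has zero area. Its complement has two components, containing $0$ and $\infty$ respectively. By the Hartogs–Rosenthal and Runge theorems, Laurent polynomials are dense in $C(\Gamma)$.

For $h\in C(\Gamma)$ and $z\in Y$ put
$$Q_h(z)=\frac12\int_{-z}^{z}h(x)\frac{x'}{E_0}\,dz,$$
integrating along $Y$. By (3.3), $h\mapsto Q_h$ is a bounded linear map $C(\Gamma)\to C(Y)$. The condition $Q_h(1)=1$ and the two conditions in (2) define a closed affine subspace $\mathcal A\subset C(\Gamma)$ of finite codimension. Condition (3) is open in $h$.

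These conditions can be met simultaneously. Choose an odd continuous function $Q^0$ on $Y$, smooth on each segment, which equals $z$ on $[-1,1]$ and near $0$, and equals $\pm q$ on $\pm I$ and near $\pm iH$. Use the freedom on the vertical segment to arrange that
$$\operatorname{Im}\int_0^{iH}3(Q^0-z)\,dz=-\tfrac1{100}.$$
The function $(Q^0)'E_0/x'$ vanishes near the vertices and descends to some $h^0\in C(\Gamma)$. We have $Q_{h^0}=Q^0$, so $h^0\in\mathcal A$, and the corresponding value of $g$ is $-1/100$.

A dense linear subspace of a normed space is dense in each closed affine subspace of finite codimension. So some Laurent polynomial $h\in\mathcal A$ satisfies (3). Put $f(x)=\frac12(h(x)+h(1/x))$. Since $x'/E_0$ is even, $Q$ is odd and agrees with $Q_h$ on $Y$. Finally, $Q'$ is periodic and $Q(1)=1$, which gives (1). ∎

The functions $P$ and $G$ are bounded and $1$-periodic on $U$, with $P$ odd and $G$ even. By (3.2), the derivative of $Q(-Tz)$ on $U_0$ is $-Q'(z)/4$. Letting $z\to iH$ and using that $Q$ is odd, we get
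$$Q(Tz)+q=\tfrac14\,(Q(z)-q)\qquad(z\in U_0).\tag{3.4}$$
In particular $\int_{I'}(Q-q)\,dz=0$ as well. Integrating $G'=3(Q-z)$ along $I$ and $I'$ now gives
$$\operatorname{Im}G(iH+s)=g-3s\big(H+\tfrac35a\big)\qquad\text{for }s\in\{-\ell,0,64\ell\}.\tag{3.5}$$

### 3.4. The vector field and its charts

Choose an integer $d\ge0$ such that $x^df(x)$ is a polynomial, and put $E=x^dE_0$. By (3.1), $E^3x'=u(x)$, where
$$u(x)=\mathrm{const}\cdot x^{3d+1}\prod_\pm(x-p_\pm)^2(x-r_\pm).$$
Also $E'/E=\Lambda(x)x'$, where $\Lambda(x)=d/x+\sum_ve_v/(x-v)$. Define
$$X=y^3u(x)\Big[\partial_x-\big(\Lambda(x)\,y+x^df(x)\,y^2\big)\partial_y\Big].$$
Since $u\Lambda$ is a polynomial, $X$ has the form required in Proposition 2.1.

For $\varepsilon=\pm1$, $z\in U$ and $W:=A+Q(z)\ne0$, put
$$\Psi_\varepsilon(z,A)=\Big(x(\varepsilon z),\ \frac{\varepsilon}{W\,E(\varepsilon z)}\Big).$$
Then
$$\partial_z\Psi_\varepsilon=W^3\,X\circ\Psi_\varepsilon .\tag{3.6}$$
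Indeed, for $\varepsilon=1$ and $y=1/(WE)$ we have $W^3y^3u=x'$ and $\partial_zy=-x'(\Lambda y+x^dfy^2)$. The case $\varepsilon=-1$ follows from $\Psi_{-1}(z,A)=\Psi_1(-z,-A)$.

By (3.4) and $5q=-3ia$,
$$\tfrac14(A-3ia)+Q(Tz)=\tfrac14\,(A+Q(z))\qquad(z\in U_0).\tag{3.7}$$
Periodicity, (3.2) and (3.7) give the transition rules
$$\Psi_\varepsilon(z+1,A)=\Psi_\varepsilon(z,A+1),\qquad \Psi_\varepsilon(z,A)=\Psi_{-\varepsilon}\big(Tz,\tfrac14(A-3ia)\big).\tag{3.8}$$
The first holds for $z\in U$ and the second for $z\in U_0$.

## 4. Proof of Proposition 2.1

### 4.1. Time functions

For $k\ge0$ write $R=2^k$, and for $|w|<2$ put
$$A_k(w)=R-ia+wR^{-2}.$$
Then $A_{k+1}=\frac14(A_k+7R-3ia)$. Define recursively
$$\tau_k(z,w)=B_k(w)+\int_{-iH}^z(A_k(w)+Q)^3\,dz,\qquad B_0=0,\qquad B_{k+1}(w)=\tau_k(7R+iH,w).$$
For $z\in U_0$ we have
$$\tau_{k+1}(Tz,w)=\tau_k(7R+z,w).\tag{4.1}$$
Indeed, the two sides have the same $z$-derivative by (3.7) and $T'=4^3$, and they agree as $z\to iH$.

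In the rest of this section $k$ is large. All estimates are uniform for $|w|<2$ and for $z\in U\cup V$ with $-2\le\operatorname{Re}z\le7R+2$. Put $\varrho=R+\operatorname{Re}z$, so that $\varrho\asymp R$. Since $P$ is bounded,
$$\partial_z\tau_k=\varrho^3+O(R^2).\tag{4.2}$$

**Lemma 4.1.** *We have $\tau_k(z,w)=\tau_k(z,0)+O(R)$, $\operatorname{Re}\tau_k\asymp R^4$, and*
$$\operatorname{Im}\tau_k(z,0)=1024R^3-(a-\operatorname{Im}z)\varrho^3+\varrho^2\operatorname{Im}G(z)+20gR^2+O(R).\tag{4.3}$$

*Proof.* By the normalization of $G$, the function $3P^2-2G$ has a periodic primitive $G_1$. Choose its additive constant so that $P^3-G_1$ also has a periodic primitive $G_0$. Both are bounded. With $\zeta=z+A$, set
$$\Theta(z,A)=\tfrac14\zeta^4+\zeta^2G(z)+\zeta G_1(z)+G_0(z).$$
Then $\partial_z\Theta=(\zeta+P)^3=(A+Q)^3$, so
$$\tau_k(z,w)=B_k(w)+\Theta(z,A_k(w))-\Theta(-iH,A_k(w)).\tag{4.4}$$

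Since $\partial_A\Theta=O(R^3)$, changing $w$ changes each $\Theta$ term by $O(R)$. Summing over the previous values of $k$ gives $B_k(w)=B_k(0)+O(R)$. This proves the first claim.

For $w=0$ we have $\zeta=\varrho-i(a-\operatorname{Im}z)$. Hence
$$\operatorname{Re}\Theta=\tfrac14\varrho^4+O(R^2),\qquad \operatorname{Im}\Theta=-(a-\operatorname{Im}z)\varrho^3+\varrho^2\operatorname{Im}G(z)+O(R).$$
We have $G(7R+iH)=G(-iH)=G(iH)$ and $8^3(a-H)=a+H$. Therefore $B_{k+1}(0)-B_k(0)$ has real part $\frac{4095}4R^4+O(R^2)$ and imaginary part $63gR^2+O(R)$. Summing geometric series gives
$$\operatorname{Re}B_k(0)=\tfrac{273}4R^4+O(R^2),\qquad \operatorname{Im}B_k(0)=21gR^2+O(R).$$
Substitution in (4.4) proves the remaining claims. ∎

### 4.2. The real trajectory

Real-time trajectories are level curves of $\operatorname{Im}\tau_k$. The next lemma shows that the zero level passes on the correct side of every vertex. Let $J_k=[-48\ell,\ 7R-\ell/4]$.

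**Lemma 4.2.** *There is $c>0$ such that, for large $k$, every $z\in V_\pm$ with $\operatorname{Re}z\in J_k$ satisfies $\pm\operatorname{Im}\tau_k(z,0)\ge cR^2$.*

*Proof.* Write $z=j\pm(iH+s)$ with $j\in\mathbb Z$ and $s\in\{-\ell,0,64\ell\}$. Put $m=R+j$.

*Upper vertices.* By (4.3) and (3.5),
$$\operatorname{Im}\tau_k(z,0)=1024R^3-2m^3+\big(g-\tfrac{24}5as\big)m^2+20gR^2+O(R).$$
Note that $\frac{24}5a\cdot64\ell=1.575936$.

If $j\le7R-1$, then $1024R^3-2m^3\ge384R^2-O(R)$. The next two terms have total modulus at most $128R^2$, so the claim holds.

Otherwise $j=7R$ and $s=-\ell$. The expression is then $(84g+1.575936)R^2+O(R)$, and $84g>-1.4$.

*Lower vertices.* Since $G$ is even, (4.3) and (3.5) give
$$\operatorname{Im}\tau_k(z,0)=1024(R^3-m^3)+\big(g+\tfrac65as\big)m^2+20gR^2+O(R).$$
If $j\ge1$, then $R^3-m^3\le-m^2$. The claim follows from $\frac65as<1$ and $g<0$.

Otherwise $j=0$ and $s\in\{-\ell,0\}$. The expression is then at most $21gR^2+O(R)$, and $g<0$. ∎

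For $s\in J_k$, the set $U\cap\{\operatorname{Re}z=s\}$ is an open vertical interval. By (4.2), $\operatorname{Im}\tau_k(\cdot,0)$ increases along it, with derivative $\asymp R^3$. It is positive near the upper endpoint and negative near the lower one. This follows from Lemma 4.2 if the endpoint is a vertex, and from (4.3) if the endpoint has height $\pm(H+1)$.

So there is a unique zero $s+ih_k(s)$ on this interval. By the implicit function theorem, (4.2) and (4.3), the function $h_k$ is smooth and
$$h_k'(s)=O(1/R),\qquad h_k(s)=a-\frac{1024R^3}{(R+s)^3}+O(1/R).\tag{4.5}$$
Thus $|h_k|\le H+O(1/R)$. Moreover $h_k(s)=-H+O(1/R)$ for $|s|\le1$, and $h_k(s)=H+O(1/R)$ for $|s-7R|\le1$.

By Lemma 4.2 and (4.2), each vertex with abscissa in $J_k$ is at vertical distance at least $c/R$ from the graph of $h_k$. The other slits are at horizontal distance at least $\ell/4$ from the graph. Since the slope is at most $1$,
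$$\operatorname{dist}(\operatorname{graph}h_k,\ \partial U)\ge c/R.\tag{4.6}$$

Along the graph, $\tau_k(\cdot,0)$ is real and strictly increasing. Let $t_k$ be its value at abscissa $-32\ell$.

The point of the graph with abscissa $7R-\ell/2$ has the form $7R+z$ with $z\in U_0$. The point $Tz$ has abscissa $-32\ell$, and $\tau_{k+1}(Tz,0)$ is real by (4.1). So $Tz$ lies on the graph of $h_{k+1}$, and $\tau_k(7R+z,0)=t_{k+1}$.

We may therefore parametrize the graph of $h_k$ over $[-32\ell,\,7R-\ell/2]$ as $z_k(t)$, where
$$\tau_k(z_k(t),0)=t,\qquad t_k\le t\le t_{k+1}.$$
On this interval $t\asymp R^4$, by Lemma 4.1.

### 4.3. A complex neighbourhood of the trajectory

Fix $t\in[t_k,t_{k+1}]$. By (4.6), a disc of radius $c/R$ about $z_k(t)$ lies in $U$. By (4.2), $\tau_k(\cdot,w)$ is injective on this disc, and its image contains a disc of radius $\asymp R^2$ about
$$\tau_k(z_k(t),w)=t+O(R).$$
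Hence, for $|\tau-t|<2$ and $|w|<2$, the equation $\tau_k(Z,w)=\tau$ has a unique solution $Z=Z_{k,t}(\tau,w)$ in the first disc. It is holomorphic in $(\tau,w)$, and
$$Z-z_k(t)=O(R^{-2}).\tag{4.7}$$
Define
$$\Phi(\tau,w)=\Psi_{(-1)^k}\big(Z_{k,t}(\tau,w),\,A_k(w)\big).$$

These local definitions agree on overlaps. For fixed $k$ this follows from uniqueness and (4.7), because $z_k'(t)=O(R^{-3})$.

At $t=t_{k+1}$, the point $Z_{k,t}-7R$ lies in $U_0$. By (4.1), (4.7) and uniqueness, $T(Z_{k,t}-7R)=Z_{k+1,t}$. So the two definitions agree by (3.8). Finally, two discs of radius $2$ with real centres on opposite sides of $t_{k+1}$ can meet only inside the disc centred at $t_{k+1}$.

We obtain a holomorphic map $\Phi$ on the domain in Proposition 2.1, for large $t_*$. It remains to check (a)–(d).

**(a)** This follows from (3.6) and $\partial_\tau Z=W^{-3}$.

**(b)** We have $|W|\asymp R$, and $\delta(Z)\ge c/R$ by (4.6) and (4.7). Below, $x'$ and $E$ are evaluated at $(-1)^kZ$. By (3.3),
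$$|y\circ\Phi|=\frac1{|WE|}\le CR^{-\kappa},\qquad |\det D\Phi|=|W|^{-3}\,R^{-2}\,\frac{|x'|}{|W|^2|E|}\ge cR^{-C}.$$
Since $t\asymp R^4$, this gives (b). As $x$ is bounded on $U$, it also shows that $\Phi$ is bounded.

**(c)** By (4.7) and (3.3), the first coordinates of $\Phi(\tau,w)$ and $\Phi(t,0)$ differ by $O(R^{-2}R^{1-\kappa})$. The second coordinates tend to $0$.

**(d)** The first coordinate of $\Phi(t,0)$ is $x((-1)^kz_k(t))$. The point $z_k(t)$ either lies in $\{|\operatorname{Im}z|\le H\}$, or is joined to that strip by a vertical segment in $U$ of length $O(1/R)$. By (3.3), this first coordinate is within $O(R^{-\kappa})$ of $K$. So all accumulation points lie in $K\times\{0\}$.

Conversely, by (4.5), the curve $z_k$ rises from height $-H+O(1/R)$ to height $H+O(1/R)$ with slope $O(1/R)$. Modulo $\mathbb Z$, it therefore passes within $O(1/R)$ of every point of $\mathcal C$, and so does $-z_k$. Hence $(x(z),0)$ is an accumulation point whenever $|\operatorname{Im}z|<H$. These points are dense in $K\times\{0\}$, and the accumulation set is closed.

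This proves Proposition 2.1 and completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

Assume the hypotheses of the Jupiter–Lilov theorem. Since all limit maps are constant and $\Sigma$ has more than one point, the following hold:

- $\Omega$ contains no fixed point;
- no orbit in $\Omega$ converges;
- $\operatorname{diam}F^n(\Gamma)\to0$ for every compact set $\Gamma\subset\Omega$.

Since $\Sigma$ has no isolated points, we can choose $o\in\Sigma$ at which the fixed point set is a smooth curve. Take local coordinates centred at $o$ in which this curve is $\{y=0\}$. The transverse eigenvalue equals $\alpha$ on $\Sigma$, and hence on the whole local curve. So
$$y\circ F=\alpha y+O(y^2).$$

**Brjuno numbers.** We use the following theorem of Rong [Ro]; it is also a special case of the main theorem of [Ra]. *A germ that fixes $\{y=0\}$ pointwise and satisfies $y\circ F=e^{2\pi i\theta}y+O(y^2)$, with $\theta$ a Brjuno number, is holomorphically conjugate to $(x,e^{2\pi i\theta}y)$.*

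If $\theta$ were a Brjuno number, $o$ would therefore lie in the Fatou set. Since $o\in\overline\Omega$, we would have $o\in\Omega$, a contradiction.

**Roots of unity.** The argument is a variant of Fatou's snail lemma; compare [LP]. Suppose that $\alpha$ has finite order $n\ge2$. Along $\{y=0\}$ the matrix $DF$ is diagonalizable, so $D(F^n)=\mathrm{Id}$ there. Since $F^n\neq\mathrm{id}$, we can write
$$F^n(x,y)=\big(x+y^mA(x,y),\ y+y^{m+1}B(x,y)\big)$$
with $m\ge1$ maximal. After moving $o$ slightly within $\Sigma$, one of the following holds:

1. $A(0,0)\ne0$;
2. $A(x,0)\equiv0$ and $B(0,0)\ne0$.

Let $\gamma$ be a path in $\Omega$ from a point $p$ to $F(p)$, and put $\Gamma=\gamma\cup F(\gamma)\cup\dots\cup F^{2n-1}(\gamma)$. Choose $n_j$ with $F^{n_j}\to o$, and put $\Gamma_j=F^{n_j}(\Gamma)$. For large $j$, the coordinate $y$ is defined and nonzero on $\Gamma_j$, and $(y\circ F)/y=\alpha+o(1)$ there.

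The change of $\arg y$ along $F^{n_j}(\gamma)$ is congruent to $\arg\alpha+o(1)$ modulo $2\pi$. It therefore has modulus at least $2\pi/n-o(1)$. The changes along consecutive pieces of $\Gamma_j$ differ by $o(1)$. So the total change has modulus at least $4\pi-o(1)$, and $y$ takes every argument on $\Gamma_j$.

Below, $(x_k,y_k)$ denotes an orbit of $F^n$.

*Case 1.* Rescale $y$ so that $A(0,0)=1$. Choose points $(x_0^\pm,y_0^\pm)\in\Gamma_j$ with $\pm(y_0^\pm)^m>0$. Fix a small $\epsilon>0$ and put $k^\pm=\lfloor\epsilon|y_0^\pm|^{-m}\rfloor$. For large $j$ and $k\le k^\pm$, induction gives
$$y_k^\pm=y_0^\pm(1+O(\epsilon)),\qquad x_k^\pm=x_0^\pm+k(y_0^\pm)^m(1+O(\epsilon)).$$
At $k=\min(k^+,k^-)$ we obtain $\operatorname{Re}(x_k^+-x_k^-)\ge\epsilon/2$. This contradicts $\operatorname{diam}F^{n_j+nk}(\Gamma)\to0$.

*Case 2.* Rescale $y$ so that $B(0,0)=-1/m$, and put $Y_k=y_k^{-m}$. Near $o$,
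$$Y_{k+1}=Y_k+1+O(|x_k|+|y_k|),\qquad x_{k+1}=x_k+O(|Y_k|^{-1-1/m}).$$
Start at a point of $\Gamma_j$ with $Y_0>0$. For large $j$, induction shows that the orbit stays near $o$, with
$$\operatorname{Re}Y_k\ge Y_0+k/2,\qquad \sum_k|x_{k+1}-x_k|=O(Y_0^{-1/m}).$$
So this $F^n$-orbit converges to a point of $\{y=0\}$, which is fixed by $F$. The full $F$-orbit then converges too, a contradiction. ∎
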